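\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[textwidth=14cm]{geometry}

\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{definition*}{Definition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}

\title{Non Local Connectivity of the Connectedness Locus\\ at Siegel Parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that in every degree $d\geq3$ the polynomial connectedness locus fails to be locally connected at some polynomials with no parabolic cycle. These polynomials have a Siegel disk which captures a critical orbit, and every Brjuno rotation number occurs. We also show that the bundle of filled Julia sets over the Mandelbrot set fails to be locally connected above every Siegel parameter.
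\end{abstract}

\tableofcontents

\section{Introduction}

Let $\mathcal P_d\cong\C^{d-1}$ be the space of monic centered polynomials of degree $d$, and let $K(f)$ be the filled Julia set of $f$. We study the connectedness locus
\[\mathcal C_d=\{f\in\mathcal P_d;\ K(f)\text{ is connected}\}.\]
For $d=2$ this is the Mandelbrot set $\mathbf M$. In higher degree, one critical orbit may be captured by the small filled Julia set of another. The model for this situation, in the straightening theory of Inou and Kiwi \cite{IK}, is the bundle
\[\mathcal{MK}=\{(c,z)\in\C^2;\ c\in\mathbf M,\ z\in K(w\mapsto w^2+c)\}.\]

Local connectivity fails for both spaces, because of parabolic implosion:

\begin{theorem*}[Lavaurs \cite{La}, Wang \cite{Wa}]
There is a polynomial with a parabolic cycle at which $\mathcal C_3$ is not locally connected. There is a point $(c,z)$, with $c$ parabolic, at which $\mathcal{MK}$ is not locally connected.
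\end{theorem*}

Implosion is also behind the results of Epstein--Yampolsky on real cubics \cite{EY}, of Hubbard--Schleicher on multicorns \cite{HS}, and of Milnor on closures of hyperbolic components \cite{Mi3}. In the other direction, Wang \cite{Wa} proved that $\mathcal{MK}$ is locally connected above hyperbolic parameters, and at pairs where both the Yoccoz puzzle and the para-puzzle shrink. These results do not cover points in Siegel disks. Two pathologies without parabolic cycles are known, namely the non locally connected slices of Buff--Henriksen \cite{BH} and Henriksen's counterexample to combinatorial rigidity \cite{He}, but neither decides the local connectivity of the whole locus. To our knowledge, every known point of non local connectivity of $\mathcal C_d$ or $\mathcal{MK}$ has a parabolic cycle, and it has remained open whether such a cycle is necessary.

In this paper we show that it is not.

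\begin{definition*}
A polynomial $f\in\mathcal P_d$, $d\geq3$, is a \textbf{renormalizable Siegel capture} if
\begin{itemize}
\item some iterate of $f$ has a quadratic-like restriction with a fixed Siegel disk $\Delta$, of center $\alpha$;
\item a simple critical point of $f$ has an iterate in $\Delta\setminus\{\alpha\}$;
\item $d-3$ critical points, counted with multiplicity, are attracted by attracting cycles in $\C$.
\end{itemize}
\end{definition*}

The one remaining critical point belongs to the cycle of small Julia sets. Hence $f\in\mathcal C_d$, and $f$ has no parabolic cycle.

\begin{thmx}\label{thm.A}
For every $d\geq3$, the locus $\mathcal C_d$ is not locally connected at any renormalizable Siegel capture.
\end{thmx}

For the bundle, the result covers all Siegel parameters, of any period and any rotation number.

\begin{thmx}\label{thm.B}
Suppose that $w^2+c$ has a Siegel disk, and let $z$ be an interior point of its filled Julia set which is not preperiodic. Then $\mathcal{MK}$ is not locally connected at $(c,z)$.
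\end{thmx}

For a fixed Siegel disk of bounded type, the base $\mathbf M$ is locally connected at $c$ \cite{Hu}, the fiber is locally connected \cite{Pe}, and the fibers vary continuously at $c$ \cite{Do}. So these three properties together do not imply local connectivity of the bundle. The example in \cite{Wa} depends on the failure of the third.

Polynomials with a parabolic cycle form a set of real dimension $2d-4$. The new points form a larger set:

\begin{thmx}\label{thm.C}
For every $d\geq 3$ and every Brjuno number $\theta$, there is a renormalizable Siegel capture in $\mathcal P_d$ with rotation number $\theta$. The set of points where $\mathcal C_d$ is not locally connected has positive $(2d-3)$-dimensional Hausdorff measure.
\end{thmx}

The mechanism is the following. Perturb $f$ so that $\alpha$ becomes slightly repelling. The external rays landing at $\alpha$ cut $\Delta$ into many thin sectors which follow logarithmic spirals, and the captured orbit cannot change sector without escaping. We find arbitrarily small sublimbs across which the spirals turn by a definite angle. To leave such a sublimb through its root, one must therefore move the captured orbit by a definite amount.

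The plan is as follows. In Section \ref{sec.sat} we construct these sublimbs in the quadratic family, combining the parabolic explosion of Ch\'eritat and Buff--Ch\'eritat \cite{BC} with Shishikura's description of horn maps \cite{Sh}. For rotation numbers of periodic type, sharper scaling results on satellite components are proved in \cite{DLS}. Section \ref{sec.rays} describes the rays inside the perturbed Siegel disk. In Section \ref{sec.nlc} we deduce the three theorems. As in \cite{Wa}, we use a root in $\mathbf M$ as a gate which connected sets have to cross.

\section{Satellite components near a Siegel parameter}\label{sec.sat}

We begin with some classical facts, for which see \cite{DH1,Hu,Mi1,Mi2}.

\paragraph{Rotation numbers.}
Let $G$ be a polynomial with connected Julia set and $x$ a repelling fixed point of multiplier $\lambda$. The external rays landing at $x$ form a finite nonempty set, which $G$ permutes with a rotation number $a/N$. In the quotient torus $\C/(2\pi i\Z+\Z\log\lambda)$ they project to closed curves of class $N\log\lambda-2\pi i a$, for a suitable representative $a$. For a periodic point we apply this to the first return map.
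\begin{itemize}
\item[(R1)] A ray of period $N$ lands at a fixed point of $G^N$ which is repelling or has multiplier $1$. In the first case the closed ray moves continuously under perturbation of $G$, and it lands at the continuation of that point.
\item[(R2)] (Yoccoz inequality.) Some value of $\log\lambda$ lies in a closed disk of the right half-plane, tangent to the imaginary axis at $2\pi i a/N$, whose radius depends only on $\deg G$.
\end{itemize}

\paragraph{Limbs.}
Let $P_\lambda(z)=\lambda z+z^2$ and $N\geq2$. The $a/N$-\textbf{limb} consists of its root $e^{2\pi i a/N}$ and of the parameters for which $K(P_\lambda)$ is connected and $0$ is repelling with rotation number $a/N$.
\begin{itemize}
\item[(L1)] The satellite component $H_{a/N}$ is the only hyperbolic component of period at most $N$ in the limb. The root is the only parameter of the limb where $P_\lambda^N$ has a fixed point of multiplier $1$. At the root, all cycles other than $0$ are repelling with rotation number $0$.
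\item[(L2)] For $m\geq2$, exactly one parameter $b$ of the limb has a cycle of period $N$ and multiplier $e^{2\pi i/m}$. It lies on the boundary of exactly two hyperbolic components, $H_{a/N}$ and its $1/m$-satellite $H'$. In $H'$ this cycle is repelling with rotation number $1/m$.
\end{itemize}

The goal of this section is Proposition \ref{prop.sat}, which provides components $H'$ whose size is comparable to their distance from the root of the limb.

\paragraph{Notation.}
Fix a Brjuno number $\theta$ with convergents $p/q=p_k/q_k$. We usually omit the index $k$ and always assume it large. Unless stated otherwise, $o(1)$ refers to $k\to\infty$, and the constants $c,C>0$ are independent of $k$. Put $\omega=e^{2\pi ip/q}$ and $Q_\varepsilon=P_{\omega e^{2\pi i\varepsilon}}$.

\subsection{Approximate Fatou coordinates}

\begin{theorem}[{\cite[Section 1.3]{BC}}]\label{thm.explosion}
There is a holomorphic function $\psi=\psi_k$ on $\{|\zeta|^q<q^{-3}\}$ with $\psi(0)=0$ and $Q_{\zeta^q}(\psi(\zeta))=\psi(\omega\zeta)$. The sequence $(\psi_k)$ is normal, and each of its limits maps $\D$ conformally onto the Siegel disk of $P_{e^{2\pi i\theta}}$.
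\end{theorem}

Write $\xi=\zeta^q$. A sequence $M=M_k\geq1$ is \textbf{subexponential} if $\log M=o(q)$. A sequence of functions of $(\varepsilon,\zeta)$ is \textbf{tame} if, for some subexponential $M$, it is holomorphic and bounded by $M$ on $\{|\varepsilon|<1/M,\ |\xi|<1/M\}$. Sums and products of tame functions are tame. By the maximum principle, so are their quotients by $\varepsilon$, $\xi$ or $\varepsilon-\xi$, whenever these quotients are holomorphic.

Let $F_\varepsilon=\psi^{-1}\circ Q_\varepsilon\circ\psi$. Then $F_\varepsilon(\zeta)/(\omega\zeta)\to1$ locally uniformly in $\D$, uniformly for $|\varepsilon|\leq q^{-3}$. If $r=r_k\to1$ slowly enough, then $r^q<q^{-3}$, the map $\psi$ is univalent on $\D_r$, and this convergence is uniform on $\D_r$. So $(F_\varepsilon(\zeta)/\omega\zeta)^q-1$ is tame. It vanishes where $\varepsilon=\xi$, hence equals $(\varepsilon-\xi)L$ with $L$ tame. With $\xi'=F_\varepsilon(\zeta)^q$ we get
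\begin{equation}\label{eq.xi}
\xi'=\xi\bigl(1+(\varepsilon-\xi)L\bigr),\qquad \xi'-\varepsilon=(\xi-\varepsilon)(1-\xi L),
\end{equation}
and $1+\varepsilon L(\varepsilon,0)=e^{2\pi iq\varepsilon}$. Thus the increments under $F_\varepsilon$ of
\[Z=\frac1{2\pi iq^2\varepsilon}\log\frac{\xi}{\xi-\varepsilon}\qquad\text{and}\qquad\log(\xi-\varepsilon)\]
are the tame functions
\[J=\frac1{2\pi iq^2\varepsilon}\log\Bigl(1+\frac{\varepsilon L}{1-\xi L}\Bigr)\qquad\text{and}\qquad I=\log(1-\xi L).\]
Note that $J(\varepsilon,0)=1/q$ and $L(0,0)=2\pi iq$.

\begin{lemma}\label{lem.cohom}
There are a tame function $\varphi$, a constant $B=B_k$ and a subexponential $M\geq|B|$ such that, for $|\varepsilon|,|\xi|<1/M$,
\[\bigl|J+BI+\varphi(\varepsilon,F_\varepsilon(\zeta))-\varphi(\varepsilon,\zeta)-1/q\bigr|\leq M(|\varepsilon|+|\xi|)^2.\]
\end{lemma}

\begin{proof}
We compute modulo tame multiples of $\varepsilon^2,\varepsilon\xi,\xi^2$. By Cauchy's estimates, a tame function is congruent to $a_0(\zeta)+\varepsilon a_1(\zeta)+\xi a_2(\zeta)$, where the $a_j$ are tame polynomials of degree less than $q$. If $a_j(0)=0$, then $a_j(\zeta)=b_j(\zeta)-b_j(\omega\zeta)$ for a tame polynomial $b_j$, because $|1-\omega^n|\geq4/q$ for $0<n<q$. Moreover $b_j(F_\varepsilon(\zeta))-b_j(\omega\zeta)$ is a tame multiple of $\varepsilon-\xi$.

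Start with $J-1/q$, which vanishes on $\zeta=0$. Adding $b_0\circ F_\varepsilon-b_0$ removes $a_0$. The new function still vanishes on $\zeta=0$, so it has $a_1(0)=0$. The function $I$ has $a_0=a_1=0$ and $a_2(0)=-2\pi iq$. Adding a multiple $BI$ therefore gives $a_2(0)=0$. Finally, adding the increment of $\varepsilon b_1+\xi b_2$ removes $a_1$ and $a_2$. Take $\varphi=b_0+\varepsilon b_1+\xi b_2$.
\end{proof}

\paragraph{Choice of the limb.}
Enlarge $M$ to a subexponential integer $M\geq\max(q,r^{-q})$ which serves for $L,J,I,\varphi$. Put $A=M^4$. Let $N$ be the integer with $qA^6\leq N<q(A^6+1)$ and $pN\equiv-1\pmod q$, and let $a=(pN+1)/q$. For $|\sigma|\leq1$ put
\[\tau=N/q-\sigma,\qquad \varepsilon=1/(q^2\tau).\]
We use the rescaled parameter $u$ defined by
\begin{equation}\label{eq.u}
\lambda=\exp\bigl(2\pi ia/N+u/N^2\bigr).
\end{equation}
The polynomial $Q_\varepsilon$ has $u=2\pi i\sigma N/(N-q\sigma)=2\pi i\sigma+o(1)$. From now on, $\varepsilon$ is either one of these values or $0$.

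\paragraph{The charts.}
We invert the formula for $Z$, and slit the plane:
\[\xi(Z)=\frac{\varepsilon}{1-e^{-2\pi iZ/\tau}},\qquad \Sigma=\tau\Z-i\tau[0,\infty),\]
\[\Omega=\{Z;\ \im(Z/\tau)>-1,\ \dist(Z,\Sigma)>M^3\}.\]
For $\varepsilon=0$ we take the limits $\xi(Z)=1/(2\pi iq^2Z)$ and $\Sigma=-i[0,\infty)$. In that case we read $\tau\Z=\{0\}$ and $|\tau|=\infty$, and we drop the conditions on $\im(Z/\tau)$. The domain $\Omega$ is simply connected, and on it
\begin{equation}\label{eq.small}
|\varepsilon|+|\xi|\leq \frac{C}{q^2\min(\dist(Z,\tau\Z),|\tau|)}.
\end{equation}
Fix branches of $\xi^{1/q}$ and $\log(\xi-\varepsilon)$ on $\Omega$, close at $Z=iA$ to those chosen for $\varepsilon=0$, with $|\log(\xi-\varepsilon)|\leq C\log M$. The first is multiplied by $e^{2\pi i/q}$ under $Z\mapsto Z+\tau$, and the second is $\tau$-periodic. For $j\in\Z/q$ set
\[\zeta_j(Z)=e^{2\pi ij/q}\xi^{1/q},\qquad W_j(Z)=Z+B\log(\xi-\varepsilon)+\varphi(\varepsilon,\zeta_j(Z)).\]
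Then $|W_j(Z)-Z|\leq M^2$. By Rouch\'e's theorem, $W_j$ has a holomorphic inverse on $\{\im(W/\tau)>-1/2,\ \dist(W,\Sigma)>2M^3\}$. On this domain define
\[\Psi_j=\psi\circ\zeta_j\circ W_j^{-1},\qquad\text{so that}\qquad\Psi_j(W+\tau)=\Psi_{j+1}(W).\]
These maps are injective on disks of radius $1$. We write $\Psi_j^0$ when $\varepsilon=0$. A horizontal segment or half-line is \textbf{admissible} if it lies in $\{\im(W/\tau)>-1/4\}$ at distance more than $3M^3$ from $\Sigma$.

\begin{lemma}\label{lem.chart}
Let $[W,W+t/q]$ be admissible, where $t$ is an integer with $0\leq t\leq 2q|\tau|$. Let $\rho$ be the smaller of $|\tau|$ and the distance from this segment to $\tau\Z$. Then
\[Q_\varepsilon^t(\Psi_j(W))=\Psi_{j+tp}\bigl(W+t/q+O(qM/\rho)\bigr).\]
The error is holomorphic, and it is $o(1)$.
\end{lemma}

\begin{proof}
Let $Z=W_j^{-1}(W)$. By (\ref{eq.xi}), $F_\varepsilon(\zeta_j(Z))^q=\xi(Z+J)$. Along $[Z,Z+J]$ both $\log\xi$ and $\log(\xi-\varepsilon)$ vary by $O(M^{-2})$. Also $F_\varepsilon(\zeta)/(\omega\zeta)$ is the principal $q$-th root of $1+(\varepsilon-\xi)L$, since it equals $1$ where $\varepsilon=\xi$. Hence $F_\varepsilon(\zeta_j(Z))=\zeta_{j+p}(Z+J)$, and our branch of $\log(\xi-\varepsilon)$ increases by $I$. Lemma \ref{lem.cohom} and (\ref{eq.small}) give the case $t=1$, with error at most $CM\min(\dist(W,\tau\Z),|\tau|)^{-2}$. There are $q$ steps per unit length, so by induction the errors add up to $O(qM/\rho)$.
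\end{proof}

For a given $\zeta$ with $|Z|=O(A)$, the values of $W_j$ for $\varepsilon$ and for $0$ differ by $O(A^2/|\tau|)$. Therefore
\begin{equation}\label{eq.compare}
\Psi_0(W)=\Psi_0^0(W+o(1))\qquad\text{if }|W|\leq3A,\ \dist(W,\Sigma)>3M^3.
\end{equation}

\subsection{Horn maps}

\paragraph{The model.}
Let $B_*$ be the parabolic basin of $z^2+\frac14$, let $\Phi_*:B_*\to\C$ be its attracting Fatou coordinate with $\Phi_*(0)=0$, and let $\Upsilon_*:\C\to\C$ be its repelling Fatou parametrization. On the upper and lower half-planes, $\Phi_*$ has inverse branches onto two invariant domains, the \textbf{sepals}. Let $\mathcal W$ be the component of $\Upsilon_*^{-1}(B_*)$ containing an upper half-plane. The horn map $E_*=\Phi_*\circ\Upsilon_*:\mathcal W\to\C$ commutes with $W\mapsto W+1$, has critical points, and is a covering over $\C\setminus\Z$ (see \cite{Sh,BE}). We normalize $\Upsilon_*$ so that $E_*(W)-W\to0$ as $\im W\to+\infty$.

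\paragraph{The polynomial $Q_0$.}
Lemma \ref{lem.chart} and the usual limit formulas give an attracting Fatou coordinate $\Phi$ on the basin of $Q_0$, with $\Phi\circ Q_0=\Phi+1/q$. They also give a repelling parametrization $\Upsilon(W)=\lim_t Q_0^{qt}(\Psi^0_0(W-t))$. These maps satisfy
\begin{equation}\label{eq.fatou}
\Phi(\Psi^0_j(W))=W+O(qM/\rho),\qquad \Upsilon(W)=\Psi^0_0\bigl(W+O(qM/\rho)\bigr).
\end{equation}
The first formula holds when the half-line from $W$ to the right is admissible, and the second when the half-line to the left is. In each case $\rho$ is the distance from that half-line to $0$.

Let $U_0$ be the component of the immediate basin which contains $\Psi_0^0(W)$ for large $W>0$. The map $Q_0^q:U_0\to U_0$ has degree two, so there is a conformal conjugacy $\iota:B_*\to U_0$ from the model. Put $w=\Phi(\iota(0))$. The upper sepal and its images give inverse branches $\Pi_j$ of $\Phi$ on $\{\im W>\im w\}$, with
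\[Q_0(\Pi_j(W))=\Pi_{j+p}(W+1/q).\]
By (\ref{eq.fatou}) and analytic continuation from the attracting petal,
\begin{equation}\label{eq.sepal}
\Pi_j(W)=\Psi_j^0\bigl(W+O(qM/\rho)\bigr)
\end{equation}
whenever the half-line from $W$ to the right is at distance more than $4M^3$ from $\Sigma$.

\begin{lemma}\label{lem.height}
We have $|\im w|\leq5M^3$.
\end{lemma}

\begin{proof}
For $\im W$ large, (\ref{eq.sepal}) shows that $\Pi_0(W-t)$ tends to $0$, as $t\to+\infty$, along the repelling axis $\arg Z=\pi$. By Vitali's theorem it tends to $0$ for every $W$. The axis is locally constant in $W$, so it is always the same.

Suppose that $\im w<-5M^3$. Repeat the construction of $\Psi_0^0$ with the slit along the positive imaginary axis, keeping the same branches on the right. Then (\ref{eq.sepal}) holds for the new chart on the line $\im W=-5M^3$. On this line $\Pi_0(W-t)$ follows the axis $\arg Z=-\pi$, which is a different one since $q\geq2$. This is a contradiction. The other inequality follows in the same way from the lower sepal.
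\end{proof}

Define the normalized horn map $E_k(W)=\Phi(\Upsilon(w+W))-w$. By (\ref{eq.fatou}), $E_k(W)-W\to0$ as $\im W\to+\infty$. The next lemma is Shishikura's compactness argument \cite{Sh}.

\begin{lemma}\label{lem.horn}
Along a subsequence, $E_k$ converges uniformly on an upper half-plane to a map $E$. This map commutes with $W\mapsto W+1$ and satisfies $E(W)-W\to0$ as $\im W\to+\infty$. It extends to a connected domain on which it has critical points and is a covering over $\C\setminus\Z$.
\end{lemma}

\begin{proof}
For $W\in\mathcal W$, the backward orbit $\iota(\Upsilon_*(W-t))$ tends to $0$ through the repelling petal parametrized by $\Upsilon$. This holds for $\im W$ large, hence on all of $\mathcal W$ as in the previous proof. Using the inverse of $\Upsilon$ on that petal, set
\[\kappa_k(W)=\Upsilon^{-1}\bigl(\iota(\Upsilon_*(W-t))\bigr)+t-w\]
for any sufficiently large integer $t$. This map is univalent on $\mathcal W$, because $\Upsilon_*$ is injective on a left half-plane. It commutes with $W\mapsto W+1$, and $E_k\circ\kappa_k=E_*$. By (\ref{eq.fatou}) and (\ref{eq.sepal}), $\kappa_k(W)-W\to0$ as $\im W\to+\infty$.

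In the coordinate $e^{2\pi iW}$, the $\kappa_k$ are thus univalent maps on a fixed domain, tangent to the identity at $0$. By Koebe's theorem a subsequence converges to a univalent map $\kappa$. Take $E=E_*\circ\kappa^{-1}$.
\end{proof}

We pass to this subsequence. Fix $y_0\geq2$ such that, on $\{\im W\geq y_0-1\}$, we have $E_k\to E$ uniformly and $|E_k(W)-W|\leq1/2$. By analytic continuation, on this half-plane
\begin{equation}\label{eq.UP}
\Upsilon(w+W)=\Pi_0(w+E_k(W)).
\end{equation}
Adding an integer to $w$ does not change $E_k$, so we now assume $|\re w|\leq1$.

\subsection{The return map}

Let $\mathcal V=\{W;\ \im W>y_0+|\re W|\}$. On the $3$-neighborhood of $\mathcal V$ define $\Xi(W)=\Psi_0(w+W-A)$. This chart depends on $k$ and $\sigma$.

\begin{lemma}\label{lem.return}
There is a map $R_\sigma(W)$, holomorphic for $|\sigma|<1$ and $W\in\mathcal V$, such that
\[Q_\varepsilon^N\circ\Xi=\Xi\circ R_\sigma\qquad\text{and}\qquad R_\sigma(W)=E(W)+\sigma+o(1)\quad\text{uniformly}.\]
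\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{eq.pass}
Q_\varepsilon^{2Aq}(\Xi(W))=\Psi_0\bigl(w+E_k(W)+A+o(1)\bigr).
\end{equation}
If $\im W\geq A/2$, this follows from Lemma \ref{lem.chart}, because $E_k(W)=W+o(1)$ and $|w|=o(A)$.

Suppose that $\im W\leq A/2$. By (\ref{eq.compare}), (\ref{eq.fatou}) and (\ref{eq.UP}),
\[\Xi(W)=\Pi_0\bigl(w+E_k(W)-A+o(1)\bigr).\]
We follow this orbit in the sepals. Koebe's theorem gives $|\psi'|\geq c/q$ where $|\xi|\leq r^q/2$. Near $Z=2iA$, for $\varepsilon=0$, we have $W_j'=1+o(1)$, $\zeta_j'=-\zeta_j/(qZ)$ and $|\zeta_j|\to1$. So (\ref{eq.sepal}) gives $|\Pi_j'(2iA)|\geq c/(q^2A)$.

In the half-plane where $\Pi_j$ is univalent, every point $X$ of the rectangle
\[|\re X|\leq2A,\qquad 1/2\leq\im(X-w)\leq A\]
is at hyperbolic distance at most $\log(CA)$ from $2iA$. By Koebe's distortion theorem, $|\Pi_j'(X)|\geq c/(q^2A^3)\geq A^{-4}$. Since $|Q_\varepsilon-Q_0|\leq C|\varepsilon|$ on $K(Q_0)$, we obtain on this rectangle
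\[Q_\varepsilon(\Pi_j(X))=\Pi_{j+p}\bigl(X+1/q+O(A^4|\varepsilon|)\bigr).\]
Over $2Aq$ steps the errors add up to $O(1/A)$. Hence the orbit stays in the rectangle and ends at $\Pi_0(w+E_k(W)+A+o(1))$. Now (\ref{eq.sepal}) and (\ref{eq.compare}) give (\ref{eq.pass}).

In both cases, the remaining $N-2Aq$ steps follow an admissible segment. Since $Np\equiv-1\pmod q$, Lemma \ref{lem.chart} yields
\[Q^N_\varepsilon(\Xi(W))=\Psi_{-1}\bigl(w+E_k(W)-A+N/q+o(1)\bigr)=\Xi\bigl(E_k(W)+\sigma+o(1)\bigr).\]
As $\Xi$ is injective on unit disks, this determines $R_\sigma$ and shows that it is holomorphic.
\end{proof}

\subsection{Size of the second satellites}

\begin{proposition}\label{prop.sat}
Along a subsequence of the convergents $p/q$ of $\theta$ there are fractions $a/N$ with
\[aq-pN=1,\qquad N/q\to\infty,\qquad\log N=o(q),\]
and there are an integer $m\geq2$ and a disk $\mathcal D\Subset\{\re u>0\}$, both independent of $k$, with the following property. In the coordinate (\ref{eq.u}), the $1/m$-satellite $H'_k$ of $H_{a/N}$ contains $\mathcal D$, and its root $b_k$ converges to a point with $\re u>0$.
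\end{proposition}

\begin{proof}
The fractions are those chosen above. By Lemma \ref{lem.horn}, $E$ is not the identity, so
\[E(W)=W+c_0e^{2\pi i\nu W}\bigl(1+O(e^{2\pi iW})\bigr),\qquad c_0\neq0,\ \nu\geq1.\]
For small $\sigma\neq0$ with $|\arg(i\sigma)|<3\pi/4$, the map $T_\sigma=E+\sigma$ therefore has a fixed point $W(\sigma)\in\mathcal V$, holomorphic in $\sigma$. As $\sigma\to0$, its real part is bounded, its imaginary part tends to $+\infty$, and its multiplier satisfies $\mu(\sigma)\to1$ and $\mu'(\sigma)\to-2\pi i\nu$. So $\mu$ has a holomorphic inverse on the sector $|\arg(1-\mu)|<2\pi/3$ near $1$.

Fix $\eta>0$ small and $m$ large, and put $\sigma_0=\mu^{-1}(e^{2\pi i/m})$. By Lemma \ref{lem.return}, near the arc $\mu^{-1}[\mu(-i\eta),e^{2\pi i/m}]$ the map $R_\sigma$ has a fixed point with multiplier $\mu_k\to\mu$. Its image under $\Xi$ is a fixed point $x(\sigma)$ of $Q_\varepsilon^N$, with the same multiplier.

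\medskip
\emph{Step 1: the parameter $\sigma=-i\eta$ lies in $H_{a/N}$.}
Write $W=W(-i\eta)+v$. As $\eta\to0$, the function $(T_{-i\eta}(W)-W)/\eta$ converges uniformly on $\{\im v\geq-1\}$ to the vector field $-i(1-e^{2\pi i\nu v})$. This field has a sink at $0$, which attracts the positive imaginary axis. Hence, for $\eta$ small, the basin of $W(-i\eta)$ contains a neighborhood of $v=2i$ which is independent of $\eta$. For large $k$, the segment from $v=2i$ to its image under $R_\sigma$ thus lies in the basin of the fixed point of $R_\sigma$.

On $\mathcal V\cap\{\im v\geq1\}$ we have $|R_\sigma(W)-W+i\eta|\leq\eta/10$. By Rouch\'e's theorem we can pull the segment back indefinitely. This gives a curve $\Gamma\subset\mathcal V$ which goes to infinity in a narrow vertical cone. For fixed $k$, the definition of $\Psi_0$ gives
\[\Xi(W)\sim\mathrm{const}\cdot e^{2\pi iW/(q\tau)}\qquad\text{as }W\to\infty\text{ in }\mathcal V.\]
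So $\Xi(\Gamma)$ is a curve in the basin of $x(\sigma)$ which lands at $0$. Near $0$, along its arc from a point $z$ to $Q_\varepsilon^N(z)$, the function $\log z$ varies by less than $1$. Hence $\Xi(\Gamma)$ projects to a closed curve of class $u/N=N\log\lambda-2\pi ia$ in the quotient torus of the repelling point $0$. This curve is disjoint from the projections of the external rays, so the rotation number of $0$ is $a/N$. The period of $x(\sigma)$ divides $N$, and (L1) proves the claim.

The arc $\mu_k^{-1}[\mu_k(-i\eta),e^{2\pi i/m})$ consists of hyperbolic parameters, so it also lies in $H_{a/N}$. Its endpoint is $b_k$, which thus tends to $\sigma_0$.

\medskip
\emph{Step 2: $T_{\sigma_0}^m$ is not the identity near $W(\sigma_0)$.}
Use the extension of $E$ from Lemma \ref{lem.horn}. The iterate $T_{\sigma_0}^m$ is a covering over the complement $O$ of a set which is finite modulo $\Z$. If it were the identity near $W(\sigma_0)$, then a component of the preimage of $O$ would be mapped onto $O$ by the identity. So $T_{\sigma_0}$ would be injective on $O$. This is impossible, since it has critical points.

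\medskip
\emph{Step 3: the size of $H'_k$.}
Choose a small closed disk around $W(\sigma_0)$ which contains no other fixed point of $T_{\sigma_0}^m$. For $\sigma$ near $\sigma_0$ and $k$ large, the number of fixed points of $R_\sigma^m$ in this disk and the modulus of the sum of their indices,
\[\frac1{2\pi i}\oint\frac{dW}{W-R^m_\sigma(W)},\]
are bounded by a constant $C$, which we take large. The index of a repelling fixed point has real part less than $1/2$. So on
\[\mathcal B_k=\Bigl\{\sigma\text{ near }\sigma_0;\ \re\frac1{\mu_k(\sigma)^m-1}>2C\Bigr\}\]
one of these fixed points is non-repelling.

Thus the topological disk $\mathcal B_k$ consists of polynomials with a non-repelling cycle. It lies in the interior of the connectedness locus, so these cycles are attracting, and $\mathcal B_k$ lies in one hyperbolic component. It has $b_k$ on its boundary and $|\mu_k|>1$ on it, so $\mathcal B_k\subset H'_k$ by (L2). Since $\mu_k\to\mu$, it contains a fixed disk $\mathcal D$.

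Finally, the limits of $H_{a/N}$ and of $\mathcal B_k$ contain two disks which are tangent at $u=2\pi i\sigma_0$ from opposite sides. Both lie in $\{\re u\geq0\}$. Hence $\re(2\pi i\sigma_0)>0$.
\end{proof}

\section{Rays and sectors}\label{sec.rays}

\subsection{Families with a quadratic-like restriction}\label{sub.family}

We treat Theorems \ref{thm.A} and \ref{thm.B} together. Let $(f_s)$ be a holomorphic family of monic polynomials, parametrized by a small neighborhood $\Lambda$ of $0$ in a complex vector space. Let $y:\Lambda\to\C$ be holomorphic and let $\X\subset\Lambda$. We assume:
\begin{itemize}
\item[(H1)] $f_0$ has no parabolic cycle. An iterate $G_s=f_s^\ell$ has quadratic-like restrictions $g_s:U_s\to V$, and $g_0$ has a fixed Siegel disk $\Delta$ with center $\alpha(0)$.
\item[(H2)] The multiplier $\lambda(s)$ of the continuation $\alpha(s)$ satisfies $d\lambda(0)\neq0$, and $y(0)\in\Delta\setminus\{\alpha(0)\}$.
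\item[(H3)] If $s\in\X$, then $K(f_s)$ is connected and contains $y(s)$. If $K(g_s)$ is connected and contains $y(s)$, then $s\in\X$.
\end{itemize}
We take $\partial V$ and $\partial U_s$ smooth, with $\partial U_s$ depending smoothly on $s$, and we assume $y(s)\neq\alpha(s)$ on $\Lambda$.

When $K(g_s)$ is connected, $g_s$ is hybrid equivalent to a unique $P_{\chi(s)}$, with $\alpha(s)$ corresponding to $0$, and the dilatation is bounded independently of $s$ \cite{DH2}. Write $\lambda(0)=e^{2\pi i\theta}$. By Yoccoz's theorem \cite{Yo}, $\theta$ is a Brjuno number. We keep the notation of Proposition \ref{prop.sat}. Three further facts on straightening are needed.

\begin{itemize}
\item[(S1)] If $K(f_s)$ and $K(g_s)$ are connected, a repelling cycle of $g_s$ has the same rotation number for $G_s$ and for $P_{\chi(s)}$. Indeed, both kinds of rays avoid $K(g_s)$. If their classes in the quotient torus were different, they would form small loops around the periodic point and disconnect $K(g_s)$.
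\item[(S2)] If $s_k,s_k'\to0$ and $\chi(s_k)=\chi(s'_k)$, there are hybrid conjugacies from $g_{s'_k}$ to $g_{s_k}$ which tend uniformly to the identity. To see this, take an equivariant map of the fundamental annuli, equal to the identity outside $V$, with dilatation tending to $1$. Pull it back and glue it to the hybrid equivalence on the filled Julia set \cite[Chapter I]{DH2}. This does not increase the dilatation.
\item[(S3)] (Lyubich \cite[Section 4]{Ly}.) The holonomy along hybrid classes between two holomorphic transversals extends locally to a quasiconformal homeomorphism.
\end{itemize}

Call a sequence $s_k\to0$ \textbf{regular} if the coordinate $u$ of $\lambda(s_k)$, given by (\ref{eq.u}), stays in a compact subset of $\{\re u>0\}$.

\begin{lemma}\label{lem.transfer}
(1) Every sequence $s_k\to0$ with $\chi(s_k)=b_k$ is regular.

(2) Along a subsequence, there are a disk $\mathcal D'\Subset\{\re u>0\}$ and holomorphic maps $\mathbf s_k:\mathcal D'\to\Lambda$, tending uniformly to $0$, such that $\lambda(\mathbf s_k(u))$ has coordinate $u$ and $\chi(\mathbf s_k(u))\in H'_k$.
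\end{lemma}

\begin{proof}
(1) A $K$-quasiconformal conjugacy of repelling fixed points descends to the quotient tori. So suitable logarithms of the multipliers are at hyperbolic distance at most $\log K$ in the right half-plane (compare \cite{LP}). Now use the convergence of $b_k$.

(2) Take a holomorphic disk through $0$ in $\Lambda$ on which $\lambda$ is a coordinate. It is a transversal, because the multiplier is constant on the hybrid class of $g_0$. By (S3), in this coordinate $\chi^{-1}$ extends to a quasiconformal map near $e^{2\pi i\theta}$. It is the identity on $|\lambda|<1$. In the coordinates $u$ we obtain uniformly quasiconformal maps, on domains which exhaust $\C$, equal to the identity on $\re u<0$. A subsequence converges to a homeomorphism of $\C$. So the images of $\mathcal D$ contain a fixed disk $\mathcal D'$.
\end{proof}

\subsection{Convergence of the linearizing maps}

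Let $h:\D\to\Delta$ be conformal with $h(0)=\alpha(0)$. When $\alpha(s)$ is repelling, let $h_s$ be the entire function with
\[h_s(0)=\alpha(s),\qquad h_s'(0)=h'(0),\qquad G_s(h_s(\zeta))=h_s(\lambda(s)\zeta).\]
The next proof uses the counting argument of Siegel and Brjuno \cite{Br}. See \cite{ABC} for related statements with indifferent multipliers.

\begin{lemma}\label{lem.lin}
If $(s_k)$ is regular, then $h_{s_k}\to h$ locally uniformly on $\D$.
\end{lemma}

\begin{proof}
Put $\lambda=\lambda(s_k)$ and $\delta_k(n)=\min_{1\leq j\leq n}|\lambda^j-1|$. We have $\delta_k(n)\geq|\lambda|-1\geq c/N^2$ for all $n$. For $0<j<q$ we have $|\lambda^j-\omega^j|=O(1/N)=o(1/q)$. By the best approximation property of convergents, it follows that $\delta_k(n)\geq1/q_{l+1}$ if $n<q_{l+1}\leq q_k$. Let $\gamma>0$. By the Brjuno condition and $\log N=o(q)$, there is $\nu_0$ such that, for large $k$, we have $\delta_k(2^{\nu_0})\leq 1$ and
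\begin{equation}\label{eq.tail}
\sum_{\nu\geq\nu_0}2^{1-\nu}\log\frac2{\delta_k(2^{\nu+1})}\leq\gamma.
\end{equation}

Translate so that $\alpha(s_k)=\alpha(0)$, fix $r<1$, and conjugate $G_{s_k}$ by $\zeta\mapsto h(r\zeta)$. We get maps $\lambda\zeta+\sum_{n\geq2}c_n\zeta^n$ with $\sup_n|c_n|\to0$. It suffices to show that their linearizing series $\zeta+\sum H_n\zeta^n$ tend to the identity on $\D$.

The recursion for $H_n$ expresses it as a sum over planar rooted trees with $n$ leaves, in which each inner vertex $v$ has $l(v)\geq2$ children. The term of a tree is
\[\prod_v \frac{c_{l(v)}}{\lambda\,(\lambda^{n(v)-1}-1)},\]
where $n(v)$ is the number of leaves below $v$. Call $v$ $t$-small if $|\lambda^{n(v)-1}-1|<\delta_k(t)/2$. Such a vertex has $n(v)>t$. If another $t$-small vertex $v'$ lies below $v$, then $|\lambda^{n(v)-n(v')}-1|<\delta_k(t)$ because $|\lambda|>1$, and so $n(v)-n(v')>t$. The $t$-small vertices form a forest. In it, each vertex with at most one child accounts for more than $t$ leaves of the original tree, and these vertices are at least half of the forest. So there are at most $2n/t$ vertices which are $t$-small.

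By (\ref{eq.tail}), the divisors at the $2^{\nu_0}$-small vertices contribute a factor at most $e^{\gamma n}$. All other divisors are bounded below independently of $k$. Hence $e^{-\gamma n}|H_n|$ is at most the $n$-th coefficient of the solution of $X=\zeta+x_kX^2/(1-X)$, for some $x_k\to0$. This solution tends to $\zeta$ locally uniformly on $\D$. Since $\gamma$ is arbitrary, the lemma follows.
\end{proof}

In particular, for every $r<1$, the map $h_{s_k}$ is univalent on $\D_r$ for large $k$. We use its inverse as a coordinate $\zeta$. For $0\leq n\leq2N$, the iterate $G_{s_k}^n$ acts in this coordinate as multiplication by
\begin{equation}\label{eq.rot}
\lambda^n=e^{2\pi ian/N}\bigl(1+O(1/N)\bigr).
\end{equation}

\paragraph{Branches.}
If $\chi(s)\in H_k'\cup\{b_k\}$, then $K(g_s)\setminus\{\alpha(s)\}$ has $N$ components, whose germs at $\alpha(s)$ are permuted cyclically. We label them $K^j(s)$, $j\in\Z/N$, so that $K^0(s)$ contains the critical point of $g_s$ and the germ of $K^j(s)$ is mapped to that of $K^{j+1}(s)$.

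\begin{corollary}\label{cor.arc}
Let $(s_k)$ be regular with $\chi(s_k)\in H'_k\cup\{b_k\}$, and let $0<r<1$. For large $k$ there are a point $z\in\partial K(g_{s_k})$ with $|\zeta(z)|=r$ and a label $j$ such that $g_{s_k}^n(z)\in K^{j+n}(s_k)$ for $0\leq n\leq2N$.
\end{corollary}

\begin{proof}
The Julia set of $g_{s_k}$ is connected and locally connected, since $P_{\chi(s_k)}$ is hyperbolic or parabolic. It contains $\alpha(s_k)$ and, being invariant, it leaves $\{|\zeta|\leq r\}$. Take an arc in it from $\alpha(s_k)$, and stop at the first point $z$ with $|\zeta|=r$. By (\ref{eq.rot}), the first $2N$ images of this arc are again arcs issued from $\alpha(s_k)$. Each of them lies in the branch determined by its germ.
\end{proof}

\subsection{Dynamical rays}

Let $D=\deg G_s$. For $s\in\X$ let $\beta_s(x)$, $\re x>0$, be the point with B\"ottcher coordinate $e^x$. Its potential is $\re x$, and $G_s(\beta_s(x))=\beta_s(Dx)$.

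\begin{lemma}\label{lem.tail}
After shrinking $\Lambda$, there is $t_0>0$ with the following property. If $s\in\X$ and a periodic ray lands on $K(g_s)$, then this ray and its images lie in $U_s$ at all potentials less than $t_0$.
\end{lemma}

\begin{proof}
Let $t$ be the least potential at which a ray of the cycle meets $\partial U_s$. The image of that ray is in $\overline{U_s}$ at potential $t$ and on $\partial V$ at potential $Dt$. If $t$ is small, Koebe's theorem gives a disk of radius $c$, centered in $V$ and disjoint from $K(f_s)$, on which the potential is at most $2t$.

Suppose that this happens along a sequence with $s\to0$ and $t\to0$. By continuity of the Green function, the limit disk lies in $K(f_0)$. This contradicts Douady's theorem \cite{Do} that the filled Julia set varies continuously at polynomials without parabolic cycles.
\end{proof}

\paragraph{Sectors.}
Suppose that $s\in\X$ and that $\alpha(s)$ is repelling with rotation number $a/N$. Choose a cycle of rays landing there. It cuts the plane into $N$ sectors. We label them $S^j(s)$ by the rule used for the branches: $S^0(s)$ contains the critical point of $g_s$, and the germ of $S^j(s)$ is mapped to that of $S^{j+1}(s)$. When the branches are defined, $K^j(s)\subset S^j(s)$.

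\begin{proposition}\label{prop.spiral}
Let $(s_k)$ be a regular sequence in $\X$ such that $\alpha(s_k)$ has rotation number $a/N$. Suppose that points of $S^{j_k}(s_k)$ converge to $h(\zeta_0)$ and that points of $S^{j_k+n_k}(s_k)$ converge to $h(\zeta_1)$, where $0<|\zeta_0|=|\zeta_1|<1$. Then
\[e^{2\pi ian_k/N}\longrightarrow\zeta_1/\zeta_0.\]
\end{proposition}

\begin{proof}
We omit $s_k$ from the notation. Fix $|\zeta_0|<r_1<r_2<r_3<r_4<1$. By regularity there is $c>0$ such that $n_*=\lfloor cN^2\rfloor$ satisfies $|\lambda|^{n_*+3N}r_3\leq r_4$.

\medskip
\emph{Fundamental segments are short.}
Let $z=\beta(t+2\pi i\vartheta)$ be a point of one of the $N$ rays, with $|\zeta(z)|\leq r_1$. We claim that the arc of this ray with potentials in $[tD^{-N},tD^N]$ has length $O(N^{-1/2})$.

The potential is at most $1$ on $\{|\zeta|\leq r_4\}$, so $tD^{n_*+3N}\leq1$. Let $I_0$ be the largest subinterval of $[tD^{-N},tD^N]$ which contains $t$ and on which the ray stays in $\{|\zeta|\leq r_2\}$. Let $l$ be the length of the corresponding arc. Put
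\[Y=\beta\bigl(\{x+iv+2\pi i\vartheta;\ x\in I_0,\ |v|<c_1x\}\bigr).\]
If the constant $c_1$ is small, Koebe's theorem shows that $Y\subset\{|\zeta|\leq r_3\}$. Together with the Cauchy--Schwarz inequality, it also gives
\[\operatorname{area}(Y)\geq c\int_{I_0}x\,|\beta'(x+2\pi i\vartheta)|^2\,dx\geq \frac{c\,l^2}{2N\log D}.\]

The sets $G^n(Y)$, $0\leq n\leq n_*$, lie in $\{|\zeta|\leq r_4\}$. Each has area at least $c\operatorname{area}(Y)$, since $G$ is linear in $\zeta$. Their potentials are at most $D^{-2N}$, while the angles of distinct rays differ by at least $D^{-N}$. So sets which surround different rays are disjoint. Among those which surround the same ray, at most three meet at any point. Hence $n_*l^2/N\leq C$, that is, $l=O(N^{-1/2})$. For large $k$ the arc therefore cannot reach $|\zeta|=r_2$, so $I_0$ is the whole interval. This proves the claim.

\medskip
\emph{The rays follow spirals.}
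By the claim, the point of potential $tD^{-N}$ is close to $z$. It is mapped to $z$ by $G^N$, so its coordinate is $\lambda^{-N}\zeta(z)=e^{-u/N}\zeta(z)$. By induction, the part of the ray below $z$ is at Hausdorff distance $O(N^{-1/2})$ from the spiral $\{\zeta(z)e^{-xu};\ x\geq0\}$.

Take for $z$ the point of highest potential of the ray in $\{|\zeta|\leq r_1\}$. We see that the whole intersection of the ray with this disk is close to a single spiral. By (\ref{eq.rot}), the spiral of the $n$-th image of the ray, $0\leq n<N$, is obtained up to $o(1)$ by the rotation $e^{2\pi ian/N}$. So the rays become dense in the disk, and two adjacent rays have the same spiral up to $o(1)$.

\medskip
\emph{Conclusion.}
A point of $S^j$ near the circle $|\zeta|=|\zeta_0|$ is at distance $o(1)$ from the union of the rays. Hence it is at distance $o(1)$ from one of the two rays which bound $S^j$. These rays are mapped by $G^n$ to those which bound $S^{j+n}$. Since $u$ stays in a compact subset of $\{\re u>0\}$, each spiral crosses the circle once, at an angle bounded away from zero. The proposition follows.
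\end{proof}

\section{Non local connectivity}\label{sec.nlc}

We keep the assumptions (H1)--(H3), and write $y(0)=h(\zeta_0)$.

\subsection{Placing the marked point on two different branches}

\begin{lemma}\label{lem.two}
Along a subsequence there are labels $j_k$, integers $n_k$, and parameters $e_k,e'_k\in\X$ tending to $0$, such that $\chi(e_k),\chi(e_k')\in H'_k$ and
\[y(e_k)\in K^{j_k}(e_k),\qquad y(e_k')\in K^{j_k+n_k}(e'_k),\qquad\lim e^{2\pi ian_k/N}\neq1.\]
\end{lemma}

\begin{proof}
Consider the maps $g_{\mathbf s_k(u)}$, $u\in\mathcal D'$, of Lemma \ref{lem.transfer}, which we simply write $g$. They are hyperbolic, so their Julia sets move holomorphically, and the motion respects the dynamics and the labels. Fix $u_1\in\mathcal D'$. By Corollary \ref{cor.arc} and (\ref{eq.rot}), there are Julia points $z_k(u)$, following the motion, and labels $j_k$ such that $z_k(u_1)\to y(0)$ and
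\[g^n(z_k(u))\in K^{j_k+n}(\mathbf s_k(u))\qquad(0\leq n<N).\]
Pass to a subsequence along which $z_k$ converges to a holomorphic map $z_\infty:\mathcal D'\to K(g_0)$.

We claim that $z_\infty$ is not constant. Suppose it is, and take $t>0$ with $|\zeta_0e^{tu_1}|<1$. The functions $u\mapsto g^{N\lfloor tN\rfloor}(z_k(u))$ are uniformly bounded on $\mathcal D'$. By Lemma \ref{lem.lin} they converge to $h(\zeta_0e^{tu})$ near $u_1$. So they converge on $\mathcal D'$ to a non-constant map with values in $K(g_0)$. Its image is open and connected, hence contained in $\Delta$. Therefore $|\zeta_0e^{tu}|<1$ for all $u\in\mathcal D'$. This is false when $\re u>\re u_1$ and $|\zeta_0e^{tu_1}|$ is close enough to $1$, which proves the claim.

Near $u_1$ write $z_\infty(u)=h(\zeta(u))$. The function $\zeta$ is open. So there is $\varrho\neq1$ on the unit circle for which $\varrho\,\zeta(u)=\zeta_0$ has a solution near $u_1$. Choose $0\leq n_k<N$ with $e^{2\pi ian_k/N}\to\varrho$. Near $u_1$ we have $g^{n_k}(z_k(u))\to h(\varrho\,\zeta(u))$, and $y(\mathbf s_k(u))\to y(0)$ uniformly. By Hurwitz's theorem, each of the equations
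\[z_k(u)=y(\mathbf s_k(u)),\qquad g^{n_k}(z_k(u))=y(\mathbf s_k(u))\]
has a solution. The corresponding parameters $e_k$ and $e'_k$ belong to $\X$ by (H3).
\end{proof}

\subsection{Leaving the sublimb}

Fix $k$, a label $j$, and an angle $\vartheta$ whose orbit under multiplication by $D$ has rotation number $a/N$. Let $\X(\vartheta,j)$ be the set of $s\in\X$ such that
\begin{itemize}
\item[(i)] $\alpha(s)$ is repelling, and the ray of angle $\vartheta$ lands at it;
\item[(ii)] $y(s)\in S^j(s)$, where the sectors are defined by the cycle of this ray;
\item[(iii)] $g_s$ has a repelling cycle of exact period $N$ with rotation number $1/m$.
\end{itemize}
We do not assume here that $K(g_s)$ is connected. Note that $0\notin\X(\vartheta,j)$.

\begin{lemma}\label{lem.gate}
The set $\X(\vartheta,j)$ is open in $\X$. Every point $s$ of its boundary in $\X$ satisfies (i), (ii) and $\chi(s)=b_k$.
\end{lemma}

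\begin{proof}
Openness follows from (R1). Let $s_n\in\X(\vartheta,j)$ converge to a boundary point $s\in\X$. We may assume that points of the cycles in (iii) converge to some $x\in K(g_s)$.

By (R2), either $x$ is repelling or $(g_s^N)'(x)=e^{2\pi i/m}$. In particular $x$ is a simple fixed point of $g_s^N$, so its exact period is $N$. If it is repelling, its rotation number is $1/m$ by (R1). In the same way, either $\alpha(s)$ is repelling with rotation number $a/N$, or $\lambda(s)=e^{2\pi ia/N}$. Hence, if $K(g_s)$ is connected, $\chi(s)$ lies in the $a/N$-limb, by (S1).

We claim that $g_s^N$ has no fixed point of multiplier $1$. Otherwise $K(g_s)$ is connected, and $\chi(s)$ is the root of the limb by (L1). Then $x$ is repelling with rotation number $0$, a contradiction.

By Lemma \ref{lem.tail} and continuity of the B\"ottcher coordinate, the ray of angle $\vartheta$ for $f_s$ and its images under $G_s$ lie in $\overline{U_s}$ at potentials less than $t_0$. So this ray lands on $K(g_s)$. By the claim and (R1), its landing point is repelling and equals $\lim\alpha(s_n)=\alpha(s)$. This is (i). The closed rays move continuously at $s$, and they contain neither $y(s)$ nor the critical point of $g_s$. This gives (ii).

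Since $s\notin\X(\vartheta,j)$, the point $x$ is not repelling. So it has multiplier $e^{2\pi i/m}$, the set $K(g_s)$ is connected, and $\chi(s)=b_k$ by (L2).
\end{proof}

\begin{proposition}\label{prop.main}
Under (H1)--(H3), the point $0$ does not have arbitrarily small connected neighborhoods in $\X$.
\end{proposition}

\begin{proof}
Suppose it does. Take $e_k,e_k',j_k,n_k$ from Lemma \ref{lem.two}. By (L2) and (S1) there are angles $\vartheta_k,\vartheta_k'$ such that
\[e_k\in\X(\vartheta_k,j_k),\qquad e'_k\in\X(\vartheta'_k,j_k+n_k).\]
For large $k$, a connected neighborhood of $0$ contains $e_k$ and $e_k'$, so it meets the boundaries of both sets. By Lemma \ref{lem.gate}, we obtain sequences $s_k,s_k'\to0$ in $\X$ with
\[\chi(s_k)=\chi(s'_k)=b_k,\qquad y(s_k)\in S^{j_k}(s_k),\qquad y(s_k')\in S^{j_k+n_k}(s'_k).\]
Both are regular by Lemma \ref{lem.transfer}.

Corollary \ref{cor.arc} gives points $z'_k\in K^{j_k+n_k}(s_k')$ with $|\zeta(z'_k)|\to|\zeta_0|$. They lie in the same sector as $y(s_k')$, so $z'_k\to y(0)$ by Proposition \ref{prop.spiral}. The conjugacies of (S2) preserve the labels of the branches. They send $z_k'$ to points
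\[z_k\in K^{j_k+n_k}(s_k)\subset S^{j_k+n_k}(s_k)\]
which also tend to $y(0)$. Applying Proposition \ref{prop.spiral} to $y(s_k)$ and $z_k$, we get $e^{2\pi ian_k/N}\to1$. This contradicts Lemma \ref{lem.two}.
\end{proof}

For (H2) we use the following transversality theorem \cite{Le}: the multiplier of an indifferent cycle, if different from $1$, has nonzero differential on $\mathcal P_d$.

\begin{proof}[\textbf{Proof of Theorem \ref{thm.A}}]
Let $\Lambda$ be a small neighborhood of $f$ in $\mathcal P_d$ and $\X=\mathcal C_d\cap\Lambda$. Let $y$ be the iterate of the captured critical point which, for $f$, lies in $\Delta\setminus\{\alpha\}$. It is holomorphic because that critical point is simple. The $d-3$ attracted critical points remain attracted on $\Lambda$, and the last critical point has bounded orbit whenever $K(g_s)$ is connected. So (H1)--(H3) hold, and Proposition \ref{prop.main} applies.
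\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm.B}}]
Let $\ell$ be the period of the Siegel disk. The parameter $c$ lies on the boundary of a hyperbolic component of period $\ell$ and is not its root. So the $\ell$-th iterate has a quadratic-like restriction with a fixed Siegel disk $\Delta$ \cite{DH2,Mi2}. There is no other non-repelling cycle, and every bounded Fatou component is eventually mapped to $\Delta$. Hence some iterate of $z$ lies in $\Delta$, and it is not the center. Let $\Lambda$ be a neighborhood of $(c,z)$ in $\C^2$, let $y$ be this iterate as a function on $\Lambda$, and let $\X=\mathcal{MK}\cap\Lambda$. Then (H1)--(H3) hold, and Proposition \ref{prop.main} applies.
\end{proof}

\subsection{Siegel captures in every degree}

We use the rescaling construction of McMullen \cite{McM}, with several critical points as in \cite{Ga}.

\begin{proof}[\textbf{Proof of Theorem \ref{thm.C}}]
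Let $f_*\in\mathcal P_d$ be the Chebyshev polynomial. Its critical points $c_1,\dots,c_{d-1}$ are simple and are not postcritical. Each $f_*^2(c_j)$ is a fixed point of multiplier $\rho=d^2$. For $f$ near $f_*$, let $\rho_j(f)$ be the multiplier of the continuation of this fixed point, and let $L_{j,f}$ be its entire linearizing map with derivative $1$ at $0$. Near $c_j=c_j(f)$ write
\[f^2(z)=L_{j,f}\bigl(x_j(f)+a_j(f)(z-c_j)^2+\cdots\bigr),\qquad x_j(f_*)=0,\quad a_j(f_*)\neq0.\]
By transversality at Misiurewicz maps \cite{vS}, the $x_j$ are local coordinates on $\mathcal P_d$.

Put $j'=j$ for $j\neq2$, and $2'=1$. Since $c_{j'}$ is not postcritical for $f_*$, it has a simple preimage $w_j(f)$ under $L_{j,f}$, holomorphic in $f$. For $n$ large and $t$ in a bounded subset of $\C^{d-1}$, the equations
\[x_j(f)-\rho_j(f)^{-n}w_j(f)=\rho^{-2n}t_j\]
define a polynomial $f=f_*+O(\rho^{-n})$, and $t$ is a local coordinate. Since $\rho_j(f)^n/\rho^n\to1$, we have locally uniformly in $(t,z)$
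\[\rho^n\bigl(f^{n+2}(c_j+\rho^{-n}z)-c_{j'}\bigr)\longrightarrow L'_{j,f_*}(w_j(f_*))\,\bigl(t_j+a_j(f_*)z^2\bigr).\]
Rescale the charts and the $t_j$ linearly. Then $f^{n+2}$ converges to $z^2+t_j$ in the chart at $c_j$ for $j\neq2$, and $y=f^{n+2}(c_2)$ converges to $t_2$ in the chart at $c_1$.

Let $\theta$ be a Brjuno number. Consider the point $t^0$ at which $t_2$ is a fixed point of $z^2+t_1$ with multiplier $e^{2\pi i\theta}$, and $t_j=0$ for $j\geq3$. Fix $n$ large. For $t$ near $t^0$, the points $c_3,\dots,c_{d-1}$ are attracted by attracting cycles. The map $f^{n+2}$ has a quadratic-like restriction around $c_1$, with a fixed point $\alpha$ whose multiplier $\lambda$ is close to $e^{2\pi i\theta}$. The functions
\[(\lambda,\ y-\alpha,\ t_3,\dots,t_{d-1})\]
are coordinates whose range contains a neighborhood of $(e^{2\pi i\theta},0,\dots,0)$, because this holds in the limit.

For every Brjuno number $\theta'$ near $\theta$, the maps with $\lambda=e^{2\pi i\theta'}$ have a Siegel disk which contains a disk of radius $r(\theta')>0$ around $\alpha$. The radius can be taken measurable in $\theta'$ and independent of the other coordinates \cite{Br,Yo}. Those maps with $0<|y-\alpha|<r(\theta')$ are renormalizable Siegel captures. Taking $\theta'=\theta$ proves the first assertion. Almost every $\theta'$ is a Brjuno number, so these maps form a set of positive measure in the real hypersurface $|\lambda|=1$. Theorem \ref{thm.A} now gives the second assertion.
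\end{proof}

\end{document}
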